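\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem 1.1}
\newtheorem*{theoremB}{Theorem 1.2}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\pa}{\partial}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\inn}{\operatorname{int}}

\begin{document}

\title[Legendrian isotopy classes in a formal class]{The number of Legendrian isotopy classes\\ in a formal class}
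\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the Legendrian isotopy classes contained in one formal Legendrian isotopy class. For knots in $P\times\R$, with $P$ a punctured Riemann surface, this number is always finite, and in every homology class it takes every positive integer value. In dimension at least five it is infinite for every closed connected Legendrian in every Liouville fillable contact manifold, and also in open subsets and finite quotients of such manifolds. The Legendrians in the second statement are distinguished by Leavitt's module type, applied to the wrapped Floer cohomology of a linking disk.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Legendrian submanifolds of a contact manifold $(Y,\xi)$ which cannot be told apart by algebraic topology. Our basic example of a contact manifold is $P\times\R$, where $(P,\theta)$ is the completion of a connected Liouville domain and $\xi=\ker(dz-\theta)$. If $\dim P=2$ then $P$ is a punctured Riemann surface. Knots are oriented, contact structures are cooriented, and contactomorphisms preserve coorientations.

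Let $\dim Y=2n+1$ and let $\Lambda$ be a closed connected $n$-manifold. A \emph{formal Legendrian embedding} is a smooth embedding $f\colon\Lambda\to Y$ together with a homotopy of injective bundle maps over $f$, from $df$ to a map whose image is Lagrangian in $\xi$. Two Legendrian embeddings are \emph{formally isotopic} if a path of formal Legendrian embeddings joins them. For a Legendrian $\Lambda\subset Y$ we write $\nu(\Lambda)$ for the number of Legendrian isotopy classes which are formally isotopic to $\Lambda$.

Chekanov \cite{Ch} and Eliashberg found the first knots in $\R^3$ with $\nu>1$. Bj\"orklund \cite[Theorem 1.1]{Bj} used contact homology to show that, for a punctured Riemann surface $P$ and any $k$, each class in $H_1(P\times\R)$ contains a knot with $\nu\ge k$. More is known in the standard $S^3$. There $\nu$ is finite by a theorem of Colin, Giroux and Honda \cite{CGH}, and it has been computed for connected sums of torus knots by Etnyre and Honda \cite{EH2} and for twist knots by Etnyre, Ng and V\'ertesi \cite{ENV}. Recently Datta and Shah \cite{DS} gave non-simple knots in lens spaces, and Eagles and Rong \cite{ER} constructed invariants of knots in thickened convex surfaces.

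For $n\ge2$, Ekholm, Etnyre and Sullivan \cite{EES} found infinite families in $\R^{2n+1}$ with equal classical invariants; see also \cite{DG}. Lazarev and Sylvan \cite{LS} obtained infinite families for $n\ge4$ by inverting primes in the wrapped Fukaya category. These methods start from a Legendrian whose invariants do not vanish. In an arbitrary formal class, the representative supplied by Murphy's h-principle \cite{Mu} is loose and its invariants vanish. Moreover a Legendrian which $C^0$-approximates a loose one has no augmentation, by results of Dimitroglou Rizell and Sullivan \cite{DRS} and of Lazarev \cite{La}.

Section \ref{s:knots} deals with knots in $P\times\R$. We adapt the argument of \cite{CGH} to prove finiteness, and we find a knot with $\nu=1$ in each homology class. Connected sums with torus knots then give the sharp form of Bj\"orklund's theorem: ``at least $k$'' can be replaced by ``exactly $k$'', and $k$ cannot be infinite.

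\begin{theorem}\label{t:three}
Let $P$ be a punctured Riemann surface.
\begin{enumerate}
\item[(a)] For every $h\in H_1(P\times\R)$ and every positive integer $k$ there is a Legendrian knot $K$ in the class $h$ with $\nu(K)=k$.
\item[(b)] Every Legendrian knot $K\subset P\times\R$ has $\nu(K)<\infty$.
\item[(c)] The function $\nu$ is unbounded on every free homotopy class.
\end{enumerate}
\end{theorem}

Sections \ref{s:ring} and \ref{s:fronts} deal with $n\ge2$. For each even $m$ we construct a Legendrian in $J^1\Lambda$ which is formally isotopic to the zero section. Its front forces a ring $R$ to satisfy $R\cong R^m$ as a module over itself, and a sheaf of infinite rank shows that no smaller exponent works. We then place this Legendrian along a companion with vanishing invariants. The gluing theorem of Ganatra, Pardon and Shende \cite{GPS2} shows that $m$ can be recovered in any Liouville filling. Thus the strongest possible conclusion, which fails for knots, holds in all higher dimensions and far beyond products.

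\begin{theorem}\label{t:high}
Let $Y$ be a contact manifold of dimension at least five. Assume that some finite cover of $Y$ is contactomorphic to an open subset of the boundary of a Liouville domain. Then $\nu(\Lambda)=\infty$ for every closed connected Legendrian $\Lambda\subset Y$. More precisely, any neighborhood of $\Lambda$ contains infinitely many Legendrians formally isotopic to $\Lambda$, no two of which are related by a contactomorphism of $Y$.
\end{theorem}

There is no assumption on the topology, the Maslov class or the spin structures of $\Lambda$. For $n\ge2$ every formal Legendrian embedding is formally isotopic to a genuine one \cite{Mu}, so the theorem applies to every formal class. It covers all cosphere bundles of closed manifolds, all Brieskorn manifolds, and the standard lens spaces. It also covers $P\times\R$, which is an open subset of the contact boundary of $P\times\C$. Both theorems are proved in Section \ref{s:examples}.

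\begin{remark}
Theorem \ref{t:high} needs some hypothesis on $Y$. If $Y$ is overtwisted outside every compact set, then all closed Legendrians are loose \cite{CMP}, and $\nu=1$. We do not know whether tightness is enough. Part (c) of Theorem \ref{t:three} is a short consequence of \cite{EH2}. We do not prove the exact count (a) for every free homotopy class; see Remark \ref{r:homotopy}.
\end{remark}

\section{Preliminaries}

This section collects the results that we quote. Subsections \ref{ss:H} and \ref{ss:knots} are used for Theorem \ref{t:three}, and Subsections \ref{ss:sheaves} and \ref{ss:wrapped} for Theorem \ref{t:high}.

\subsection{A compact model for $P\times\R$}\label{ss:H}
Let $P$ be the completion of a Liouville surface $P_0$ with Liouville vector field $V$. Then $V+z\pa_z$ is a contact vector field. We call its backward flow the \emph{contraction}. Let $H$ be the handlebody $P_0\times[-1,1]$, with corners rounded so that $V+z\pa_z$ points outwards. Then $\pa H$ is convex. The contraction preserves $H$ and moves any compact set into $\inn H$. Hence smooth, formal and Legendrian isotopy classes in $\inn H$ are the same as those in $P\times\R$.

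\begin{lemma}
There is a contact embedding of $H$ into the standard $S^3$.
\end{lemma}
\begin{proof}
The surface $P_0$ is diffeomorphic to a plumbing of positive Hopf bands, and so to a page of an open book supporting the standard structure. A slightly shrunken page has a neighborhood $(P_0\times(-\epsilon,\epsilon),dz-\theta')$ with $\theta'$ a Liouville form. We may assume that $d\theta$ and $d\theta'$ give the same orientation. The linear interpolation from $\theta$ to $\theta'$ then consists of Liouville forms, so the two completions are exact symplectomorphic \cite[Proposition 11.8]{CE}. Their products with $\R$ are therefore contactomorphic. The contraction of $\theta'$ moves the image of $H$ into $P_0\times(-\epsilon,\epsilon)$.
\end{proof}

We fix such an embedding and use it to define $\tb$ and $\rot$ for all Legendrian knots in $H$. Formal Legendrian structures on a fixed knot in $\R^3$ are classified by these two numbers (see \cite[Appendix A]{Mu}), and they can be carried along any smooth isotopy. Thus two Legendrian knots in $H$ are formally isotopic if and only if they are smoothly isotopic in $H$ and have the same $\tb$ and $\rot$.

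\subsection{Legendrian knots}\label{ss:knots}

\begin{theorem}[Fuchs, Tabachnikov \cite{FT}; Ding, Geiges \cite{DiG}]\label{t:FT}
Smoothly isotopic Legendrian knots in a contact $3$-manifold have a common stabilization.
\end{theorem}

\begin{theorem}[Colin, Giroux, Honda {\cite[Th\'eor\`eme 0.8]{CGH}}]\label{t:CGH}
Let $M$ be a compact $3$-manifold with a germ of contact structure along $\pa M$. Up to diffeomorphisms which are the identity near $\pa M$, the germ has only finitely many tight extensions without Giroux torsion.
\end{theorem}

\begin{theorem}[Etnyre, Honda \cite{EH1,EH2}]\label{t:EH}
\hfill
\begin{enumerate}
\item[(a)] The connected sum of a Legendrian knot in a tight $3$-manifold with one in $S^3$ is well defined. The numbers $\tb+1$ and $\rot$ are additive, and a stabilization can be moved from one summand to the other. If the smooth type of a Legendrian knot is such a sum, then up to a compactly supported contactomorphism the knot is a sum of Legendrian representatives of the summands.
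\item[(b)] Two lists of prime Legendrian knots in $S^3$ have Legendrian isotopic sums only if they are related by Legendrian isotopies, moving stabilizations between entries, and permuting entries.
\item[(c)] Let $p>q>1$ be coprime. The representatives of the $(-p,q)$ torus knot with maximal $\tb$ are classified by their rotation numbers. These are $\pm(p-q-2qj)$ with $0\le j<(p-q)/q$. Every other representative is a stabilization of one of them.
\end{enumerate}
\end{theorem}

\subsection{Sheaves and fronts}\label{ss:sheaves}
Put $\F=\Z/2$. We regard $J^1\Lambda$ as the part of the cosphere bundle of $\Lambda\times\R$ where the $dz$-component is positive, so fronts lie in $\Lambda\times\R$ and are cooriented upwards. For a closed Legendrian $Q\subset J^1\Lambda$, let $\Sh_Q$ be the dg category of unbounded complexes of sheaves of $\F$-vector spaces on $\Lambda\times\R$ whose microsupport at infinity lies in $Q$. We call its objects sheaves. For a locally closed set $U$, the symbol $A_U$ denotes the constant sheaf on $U$ with stalk $A$, extended by zero. We use the following standard facts \cite{KS,STZ,GKS}.

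\begin{enumerate}
\item[(S1)] A sheaf in $\Sh_Q$ is locally constant off the front. For two points on a vertical line there is a natural map from the upper stalk to the lower one. If a single smooth sheet lies between the points, the cone of this map is the \emph{microstalk} $\mu$. Up to shift, the functor $\mu$ depends only on the component of $Q$.
\item[(S2)] The four stalks around a transverse crossing of two sheets form a homotopy bicartesian square. At a cusp edge, the map across both sheets is an isomorphism.
\item[(S3)] A compactly supported contact isotopy taking $Q$ to $Q'$ induces an equivalence $\Sh_Q\simeq\Sh_{Q'}$. It preserves microstalks up to shift, and it does not change a sheaf away from the projection of the support of the isotopy.
\end{enumerate}

\subsection{Wrapped Fukaya categories}\label{ss:wrapped}
For a Liouville domain $X$ and a closed Legendrian $\Lambda\subset\pa X$, let $\W(X,\Lambda)$ be the wrapped Fukaya category of $X$ stopped at $\Lambda$ \cite{GPS2}. We use coefficients in $\F$ and disregard gradings, except where we say otherwise. No Maslov or spin hypothesis is then needed. A connected $\Lambda$ has a \emph{linking disk}, which is an object of $\W(X,\Lambda)$, unique up to isomorphism.

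A \emph{pattern} is a closed connected Legendrian $Q\subset J^1\Lambda$. If $\Lambda$ is Legendrian in $Y$, we scale $Q$ towards the zero section and insert it into a standard neighborhood of $\Lambda$. The result is the \emph{satellite} $Q(\Lambda)\subset Y$. If $Q$ is formally isotopic to the zero section, then $Q(\Lambda)$ is formally isotopic to $\Lambda$.

Choose a compact interval $I$ such that the front of $Q$ lies in $\Lambda\times\inn I$, and put $\CC_Q=\W(T^*(\Lambda\times I),Q)$. Let $D\in\CC_Q$ be the linking disk. Let $T_+,T_-\in\CC_Q$ be cotangent fibers above and below the front.

\begin{theorem}[Ganatra, Pardon, Shende]\label{t:GPS}
\hfill
\begin{enumerate}
\item[(a)] With the canonical $\Z$-grading, $(\operatorname{Perf}\CC_Q)^{op}$ is equivalent to the category of compact objects in $\Sh_Q$. Cotangent fibers at points off the front correspond to objects corepresenting the stalks, and $D$ to an object corepresenting $\mu$.
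\item[(b)] Let $\Lambda\subset\pa X$ be Legendrian. The homotopy pushout of
\[
\CC_Q\longleftarrow \W(T^*\Lambda)\sqcup\W(T^*\Lambda)\longrightarrow\W(X,\Lambda)\sqcup 0
\]
maps fully faithfully to $\W(X,Q(\Lambda))$, and $D$ goes to the linking disk. Each copy of $\W(T^*\Lambda)$ is generated by a cotangent fiber. The left arrow sends the two fibers to $T_\pm$. The right arrow sends one to the linking disk of $\Lambda$ and the other to zero.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem 1.1]{GPS3}, applied after a small isotopy which makes $Q$ real analytic. Part (b) is the pushout formula \cite[Theorem 1.28]{GPS2}, together with the generation theorem and the description of linking disks in \cite[Section 1]{GPS2}. It comes from cutting the completion of $X$ into three sectors: the sector of the Liouville pair $(X,T^*\Lambda)$, a neck $T^*(\Lambda\times I)$, and $T^*\Lambda\times\C_{\operatorname{Re}\ge0}$, whose category is zero. Full faithfulness requires only $T^*\Lambda$, and not $X$, to be Weinstein. This use of the pushout formula for satellites is due to Lazarev \cite[Theorem 1.3]{La}, who also used satellites of loose Legendrians to obtain relations among linking disks.

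\section{Formal classes of knots in $P\times\R$}\label{s:knots}

In this section $P$ is a surface. We prove that $\nu$ is finite, and then find knots with $\nu=1$.

\begin{lemma}\label{l:trick}
If $\psi$ is a compactly supported contactomorphism of $P\times\R$ and $K$ is a Legendrian knot, then $\psi(K)$ is Legendrian isotopic to $K$.
\end{lemma}
\begin{proof}
Let $K_t$ be the translate of $K$ by $t$ in the $z$-direction. For large $t$ we have $\psi(K_t)=K_t$. Now use the isotopies $\psi(K_t)$ and $K_t$.
\end{proof}

\begin{proposition}\label{p:finite}
A smooth knot type in $H$ has only finitely many Legendrian isotopy classes with a given value of $\tb$.
\end{proposition}
\begin{proof}
We follow \cite[Section 5]{CGH}. Fix one such knot $K_0$ with a standard neighborhood $N$, and put $M=H\setminus\inn N$. Let $K$ be another such knot. A smooth isotopy gives a diffeomorphism $g$, compactly supported in $\inn H$, with $g(K_0)=K$. It matches the contact framings because the values of $\tb$ agree. By the neighborhood theorem we may assume that $g$ is a contactomorphism near $K_0$. Precompose $g$ with a contact isotopy which preserves $K_0$ and shrinks $N$ towards it. Then $g^*\xi=\xi$ near $N\cup\pa H$.

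The structure $g^*\xi|_M$ embeds in the standard $S^3$, so it is tight and has no Giroux torsion. By Theorem \ref{t:CGH} it lies in one of finitely many classes. Suppose that $(K,g)$ and $(K',g')$ give the same class, through a diffeomorphism $\psi$ of $M$. Extend $\psi$ by the identity. Then $g'\psi g^{-1}$ is a compactly supported contactomorphism taking $K$ to $K'$, and Lemma \ref{l:trick} applies.
\end{proof}

\begin{proposition}\label{p:one}
Every class $h\in H_1(H)$ contains a Legendrian knot $K_h$ with $\nu(K_h)=1$.
\end{proposition}
\begin{proof}
If $H$ is a ball, take a Legendrian unknot \cite{EF}. Otherwise $H_1(\pa H)$ is the direct sum of $H_1(H)$ and a non-zero lattice spanned by meridians. So $h$ lifts to a primitive class, which is represented by a non-separating simple closed curve $c\subset\pa H$. Let $\mathcal K$ be the knot type of $c$ pushed into $H$.

We claim that representatives of $\mathcal K$ with very negative $\tb$ destabilize. Isotope $c$ to meet the dividing set transversely in $2b\ge2$ points. By the Legendrian realization principle \cite{Ho} we can perturb $\pa H$, once and for all, so that $c$ is Legendrian. Its twisting relative to $\pa H$ is $-b$. Any Legendrian knot $K$ of type $\mathcal K$ cobounds an embedded annulus with $c$. The framing which this annulus gives to $K$ is an integer $t_0$ that depends only on $c$. If $\tb(K)-t_0<-b$, we can make the annulus convex, and its dividing set has more endpoints on $K$ than on $c$. So there is a boundary parallel dividing arc at $K$. It gives a bypass, and hence a destabilization of $K$ \cite{Ho,EH1}.

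Bennequin's inequality in $S^3$ bounds $\tb$ from above. With the claim and Proposition \ref{p:finite}, this shows that there are finitely many knots $K_1,\dots,K_s$ such that every representative of $\mathcal K$ is an iterated stabilization of some $K_i$. By Theorem \ref{t:FT} they have a common stabilization $K_h$.

Let $K$ be formally isotopic to $K_h$. Then $K$ and $K_h$ are stabilizations of one and the same $K_i$. The numbers of positive and negative stabilizations are determined by $\tb$ and $\rot$. Hence $K$ is Legendrian isotopic to $K_h$.
\end{proof}

\section{A ring for Legendrian satellites}\label{s:ring}

In this section we define the invariant used for Theorem \ref{t:high}. Subsection \ref{ss:type} reduces its computation to the pattern, and Subsection \ref{ss:compute} reads it off from a front.

\subsection{The module type}\label{ss:type}
Rings and ring homomorphisms are unital. For $m\ge2$, the \emph{Leavitt algebra} $L_m$ is the $\F$-algebra with generators $x_1,\dots,x_m,y_1,\dots,y_m$ and relations
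\[
y_ix_j=\delta_{ij},\qquad x_1y_1+\dots+x_my_m=1 .
\]
A homomorphism $L_m\to R$ is the same as an isomorphism $R\cong R^m$ of right modules. Let $\tau(R)$ be the least $m\ge2$ for which one exists, and $\infty$ if there is none. Leavitt \cite{Le} proved that $\tau(L_m)=m$. A homomorphism $R\to R'$ gives $\tau(R')\le\tau(R)$. Exchanging $x_i$ and $y_i$ shows that $\tau(R^{op})=\tau(R)$, so we may ignore the difference between a ring and its opposite.

\begin{definition}
For a closed connected Legendrian $\Lambda\subset\pa X$, let $R(X,\Lambda)$ be the cohomology of the endomorphism algebra of the linking disk in $\W(X,\Lambda)$. For a pattern $Q$, let $R_Q$ be the cohomology of the endomorphism algebra of $D$ in the quotient category $\CC_Q/\{T_+,T_-\}$.
\end{definition}

The objects $D$ and $T_\pm$ are disks, so they admit $\Z$-gradings. Thus $R_Q$ is the direct sum of the graded pieces of a ring which can be computed from Theorem \ref{t:GPS}(a).

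\begin{lemma}\label{l:glue}
Let $\Lambda\subset\pa X$ be a closed connected Legendrian and $Q$ a pattern.
\begin{enumerate}
\item[(a)] If $\mu$ vanishes on $\Sh_Q$, then $R(X,Q(\Lambda))=0$.
\item[(b)] If $R(X,\Lambda)=0$, then $\tau(R(X,Q(\Lambda)))=\tau(R_Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The object $D$ corepresents the zero functor, so it is zero. Its image in $\W(X,Q(\Lambda))$ is then zero as well.

(b) The linking disk of $\Lambda$ is zero. By Theorem \ref{t:GPS}(b), the functor $\CC_Q\to\W(X,Q(\Lambda))$ sends both $T_\pm$ to zero. It factors through the quotient and gives a homomorphism $R_Q\to R(X,Q(\Lambda))$.

In the other direction, the functor $\CC_Q\to\CC_Q/\{T_+,T_-\}$ vanishes on both copies of $\W(T^*\Lambda)$. Together with the zero functor on $\W(X,\Lambda)$, it defines a functor on the homotopy pushout. By full faithfulness, the endomorphism ring of $D$ in the pushout is $R(X,Q(\Lambda))$. This gives a homomorphism $R(X,Q(\Lambda))\to R_Q$. Rings with homomorphisms in both directions have the same $\tau$.
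\end{proof}

\subsection{Computing from the front}\label{ss:compute}
Consider $m$ consecutive smooth sheets of a front over an arc in $\Lambda$. We say that they form a \emph{half twist} if, along the arc, the lowest sheet first crosses the others transversely one after another, and then these $m-1$ sheets form a half twist. A single sheet is a half twist.

\begin{lemma}\label{l:twist}
Suppose that $m$ sheets of the front of a pattern $Q$ form a half twist. Then the cone of the map across all $m$ sheets is, as a functor on $\Sh_Q$, a direct sum of $m$ shifts of $\mu$.
\end{lemma}
\begin{proof}
Call the initially lowest sheet $S$. Let $A^+$ and $A^-$ be the stalks above and below all $m$ sheets. Let $A'$ be the stalk above $S$ and below the others, and $A''$ the stalk below $S$ and above the others. By (S2), the squares at the crossings of $S$ compose to a bicartesian square with corners $A^+,A',A'',A^-$. Hence
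\[
\operatorname{cone}(A^+\to A^-)\cong\operatorname{cone}(A'\to A^-)\oplus\operatorname{cone}(A''\to A^-).
\]
The first summand is a shift of $\mu$. The second is the cone across the other $m-1$ sheets, and we conclude by induction.
\end{proof}

Let $E_m=L_m[u,u^{-1}]$, where $u$ is central of degree one and the differential is zero. As a right dg module over itself, $E_m$ is isomorphic to $E_m[1]$ and to $E_m^{\oplus m}$. Therefore
\begin{equation}\label{e:swindle}
A\otimes_\F E_m\cong E_m
\end{equation}
for every complex $A$ whose total cohomology has dimension $1$ or $m$.

\begin{definition}
A pattern $Q\subset J^1\Lambda$ has \emph{type $m$} if the following hold.
\begin{enumerate}
\item[(P1)] Over a neighborhood of some arc in $\Lambda$, the whole front consists of $m+1$ smooth sheets. The lower $m$ form a half twist and stay below the top sheet.
\item[(P2)] There is a sheaf $\GG$ of right dg $E_m$-modules which lies in $\Sh_Q$, vanishes for large $|z|$, and has microstalk isomorphic to $E_m$.
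\end{enumerate}
\end{definition}

\begin{lemma}\label{l:type}
If $Q$ has type $m$, then $\tau(R_Q)=m$.
\end{lemma}
\begin{proof}
Let $T_0$ be a cotangent fiber between the half twist and the top sheet. By Lemma \ref{l:twist} and Theorem \ref{t:GPS}(a), there is an exact triangle whose terms are $T_-$, $T_0$ and a sum of $m$ shifts of $D$. There is another whose terms are $T_0$, $T_+$ and one shift of $D$. In the quotient $T_\pm=0$, so $D$ is isomorphic to a sum of $m$ shifts of itself. The inclusions and projections of the summands define a homomorphism $L_m\to R_Q$. Thus $\tau(R_Q)\le m$.

Next consider the cohomological functor $H^*\operatorname{Hom}(-,\GG)$ from compact objects of $\Sh_Q$ to graded right $E_m$-modules. It vanishes on $T_\pm$, since the corresponding stalks of $\GG$ vanish. So it factors through the quotient. Its value on $D$ is the free module $E_m$. We obtain homomorphisms
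\[
R_Q\longrightarrow\operatorname{End}_{E_m}(E_m)=E_m\xrightarrow{\ u\mapsto1\ }L_m ,
\]
and hence $\tau(R_Q)\ge\tau(L_m)=m$.
\end{proof}

\section{Front diagrams}\label{s:fronts}

In this section $\Lambda$ is any closed connected manifold of dimension $n\ge2$. Subsection \ref{ss:formal} gives a criterion for a pattern to be formally isotopic to the zero section, and Subsection \ref{ss:moves} describes two moves on fronts. The patterns are constructed in Subsection \ref{ss:patterns}.

\subsection{Formal isotopies}\label{ss:formal}
Let $f_t\colon\Lambda\to J^1\Lambda$ be a generic homotopy of Legendrian immersions from the zero section to an embedding. Its trace $\Lambda\times[0,1]\to J^1\Lambda\times[0,1]$ has finitely many transverse double points and induces an isomorphism on $\pi_1$. Fix a base point in the source, and local orientations of source and target there. For each double point, order the two preimages and join them to the base point by paths with homotopic images. Transporting the orientations along these paths gives the double point a sign. We call the sum of the signs a \emph{count} of the homotopy. It may depend on the choices.

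The next lemma is the usual Whitney trick for regular homotopies; compare \cite[Chapter 7]{CE}. We give a proof because $\Lambda$ need not be simply connected.

\begin{lemma}\label{l:whitney}
If some count of $f_t$ is zero, then $f_1$ is formally isotopic to the zero section.
\end{lemma}
\begin{proof}
Pair the double points so that the signs in each pair are opposite. The chosen paths give each pair a null-homotopic Whitney circle which satisfies the orientation condition. Since $n+1\ge3$, the Whitney trick gives a regular homotopy, relative to the boundary, from the trace to a concordance. The codimension is also $n+1\ge3$. By Hudson's theorem that concordance implies isotopy \cite{Hu}, the concordance is isotopic relative to the boundary to the trace of a smooth isotopy $g_t$.

The differentials of the two traces are thus joined by a family of injective bundle maps $T\Lambda\oplus\R\to TJ^1\Lambda\oplus\R$ over $\Lambda\times[0,1]^2$. This base has dimension $n+2\le2n$, and the unit sphere in the target is $2n$-connected. So we may assume that all the maps send the last basis vector to itself. Dividing by this vector, we get a homotopy from $df_t$ to $dg_t$ through injective bundle maps, fixed for $t=0,1$. Parallel transport, for a connection preserving $\xi$ and its symplectic structure, turns it into a homotopy over $g_t$. This homotopy joins $dg_t$ to a map with Lagrangian image in $\xi$, as required.
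\end{proof}

\subsection{Two moves}\label{ss:moves}
We write local coordinates on $\Lambda$ as $x=(x_1,x'')$.

\emph{Making cusps.} Let $\gamma_s$, $0\le s\le1$, be the plane fronts which perform the first Legendrian Reidemeister move on a horizontal line. Let $s(x'')$ be a bump function equal to $1$ near the origin. Replace a piece of a horizontal sheet by
\[
\{(x_1,x'',z):(x_1,z)\in\gamma_{s(x'')}\}.
\]
This is a Legendrian isotopy. Near $x''=0$ it creates two flat cusp edges, which point in the two directions of the $x_1$-axis. We may put them above or below the sheet.

\emph{Pushing.} This is Eliashberg's stabilization construction \cite[Section 7.4]{CE}. Let the graphs of $f<g$ be adjacent sheets over a disk $\Delta$, and let $N\subset\inn\Delta$ be a compact domain. Choose $\psi\ge0$, supported in $\inn\Delta$, with regular value $1$ and with $\{\psi\ge1\}=N$. We take $\psi$ to be Morse on $N$, with maximum close to $1$. Replace $f$ by $f+t\psi(g-f)$, $0\le t\le1$.

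This is a regular homotopy between embeddings. Its double points occur where $t\psi=1$ and $d\psi=0$, so there is one for each critical point of $\psi$ in $N$. Choose the paths for all of them by extending one fixed pair of paths inside the two sheets. Then the sign of a double point is that of $\det\operatorname{Hess}(-\psi)$, times a sign $\varepsilon$ which does not depend on $\psi$. So the move adds $\varepsilon\chi(N)$ to the count. Since $n\ge2$, the number $\chi(N)$ can be any integer.

\subsection{The patterns}\label{ss:patterns}

\begin{lemma}\label{l:zero}
There is a pattern $Z$, formally isotopic to the zero section, such that $\mu$ vanishes on $\Sh_Z$. The same holds for the preimage of $Z$ in $J^1\tilde\Lambda$, for every connected finite cover $\tilde\Lambda\to\Lambda$.
\end{lemma}
\begin{proof}
Make cusps on the zero section. Close to one cusp edge, push the lower sheet through the upper one over a non-empty domain with $\chi(N)=0$. By Lemma \ref{l:whitney} the result $Z$ is formally isotopic to the zero section. The cone across these two sheets is zero by (S2), because they meet at a cusp edge. They also cross, so by Lemma \ref{l:twist} this cone is a sum of two shifts of $\mu$. Hence $\mu=0$. The argument is local, so it applies in covers too.
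\end{proof}

\begin{proposition}\label{p:pattern}
For every even $m\ge2$ there is a pattern $Q_m$ of type $m$ which is formally isotopic to the zero section.
\end{proposition}
\begin{proof}
Write $m=2g$. We first build a link which consists of one copy of $\Lambda$ and $g$ spheres, and which carries a compactly supported sheaf of finite rank. We then use \eqref{e:swindle} to join the components.

\emph{Step 1: a sphere generated by functions on the circle.} This is a simple case of the wrinkling of Eliashberg and Mishachev \cite{EM1}. Fix a closed disk $\Omega\subset\Lambda$. Cover $\Lambda$ by the interiors of closed disks $\Delta_0,\dots,\Delta_r$, where $\Omega\subset\inn\Delta_0$ and the other disks miss $\Omega$. Choose disjoint closed intervals $I_i\subset(0,1)$. Round the corners of the balls $\Delta_i\times I_i$, and join them by $r$ thin tubes which lie over $\Lambda\setminus\Omega$. We get a single smooth ball
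\[
B\subset\Lambda\times(0,1)\subset\Lambda\times S^1,\qquad S^1=\R/\Z .
\]
Its interior projects onto $\Lambda$, and over $\Omega$ it equals $\Omega\times I_0$.

Let $\rho(x,w)$ be a function on $\Lambda\times S^1$ which is negative inside $B$, positive outside $B$, and regular along $\pa B$. Every circle $\{x\}\times S^1$ meets $\inn B$. So we can make all the integrals $\int\rho(x,w)\,dw$ negative, by decreasing $\rho$ on a compact subset of $\inn B$. We can then make them zero, by increasing $\rho$ near $w=0$. Now $F(x,w)=\int_0^w\rho(x,v)\,dv$ is a function on $\Lambda\times S^1$. It generates the Legendrian immersion
\[
\pa B\to J^1\Lambda,\qquad(x,w)\mapsto(x,\pa_xF,F),
\]
which we call $\Sigma$.

The sphere $\Sigma$ is Legendrian regularly homotopic to the standard unknot. Indeed, the same formulas give a Legendrian immersion for any ball in $\Lambda\times(0,1)$ and any defining function, with no condition on the integrals. Isotope $B$ to a small round ball. Then interpolate linearly near this ball between $F$ and $w^3/3+(|x|^2-\epsilon)w$, in coordinates centered at the ball.

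Let $\FF$ be the derived direct image of $\F_{\{z\ge F(x,w)\}}$ under the projection $\Lambda\times S^1\times\R\to\Lambda\times\R$. Its microsupport at infinity lies in $\Sigma$ \cite[Proposition 5.4.4]{KS}. It vanishes for $z\ll0$ and is constant with stalk $H^*(S^1)$ for $z\gg0$. For $x\in\Omega$ the function $F(x,\cdot)$ has exactly two critical points, with values $f_-(x)<f_+(x)$. Restriction to the minimum splits off the degree zero part of $\FF$. So over $\Omega$ we have
\[
\FF\cong\F_{\{z\ge f_-\}}\oplus\F_{\{z\ge f_+\}}[-1].
\]

\emph{Step 2: the link.} Take $g$ generic small perturbations of $F$. They give disjoint embedded spheres $\Sigma_1,\dots,\Sigma_g$ and sheaves $\FF_1,\dots,\FF_g$. Let $\Lambda'$ be the Legendrian whose front is a slice $\{z=c\}$ above all of their fronts. Restrict $\FF_1\oplus\dots\oplus\FF_g$ to $\{z<c\}$ and extend by zero. The resulting sheaf $\GG_0$ has compact support, and its microsupport at infinity lies in $\Lambda'\cup\Sigma_1\cup\dots\cup\Sigma_g$. Its microstalk has total dimension $1$ on each sphere and $m$ on $\Lambda'$. Over $\Omega$,
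\begin{equation}\label{e:sum}
\GG_0\cong\bigoplus_{i=1}^m\F_{\{f_i\le z<c\}}[d_i],
\end{equation}
where the $d_i$ are integers and the graphs of $f_{2j-1}$ and $f_{2j}$ belong to $\Sigma_j$.

Because \eqref{e:sum} is a direct sum, we may change the functions $f_i<c$ independently on compact subsets of $\inn\Omega$, and change the sheaf accordingly. This moves the spheres by regular homotopies. We use this freedom to arrange three things. Over one small disk the $m$ graphs form a half twist. Over a second disk $\Delta$ the functions are constants $f_1<\dots<f_m$. Elsewhere they are generic, so that the link is embedded. All later changes take place over $\Delta$, so (P1) will hold at the end.

\emph{Step 3: joining the components.} Put $f_{m+1}=c$. For $j=1,\dots,g$ we join the sheets $f_{2j}$ and $f_{2j+1}$, using disjoint small disks in $\Delta$. Make cusps above the lower sheet and below the upper one, so that two cusp edges face each other at the same height. After scaling $x$ and translating $z$, we can arrange that the front is
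\[
z^2=\phi_0(x)^3,\qquad\phi_0(x)=x_1^2-1,
\]
in a thin open box $O$ around the segment $\{|x_1|\le1,\ x''=0,\ z=0\}$. We choose $O$ so that the front misses its top and bottom. Carry $\GG_0$ along these isotopies by (S3).

For a function $\phi(x)$ with regular value zero, put
\[
U(\phi)=\{\phi>0,\ -\phi^{3/2}\le z<\phi^{3/2}\}.
\]
The microsupport at infinity of $\F_{U(\phi)}$ is the Legendrian with front $z^2=\phi^3$ \cite[Example 5.3.4]{KS}. In $O$, the set $U(\phi_0)$ has two components $U_\pm$, and the region outside them is contractible. Let $A$ be the stalk of $\GG_0$ on this outer region. By (S2), the vertical maps from $A$ to the stalk in $U_\pm$ and back to $A$ compose to an isomorphism. So the constant sheaf splits off (see \cite[Section 3]{STZ}), and
\[
\GG_0|_O\cong A_O\oplus(A_-)_{U_-}\oplus(A_+)_{U_+}.
\]
Here $A_\pm$ are shifts of the microstalks of the two components, so they have total dimension $1$ or $m$. Now tensor with $E=E_m$. By \eqref{e:swindle},
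\[
(\GG_0\otimes E)|_O\cong(A\otimes E)_O\oplus E_{U(\phi_0)}
\]
as sheaves of dg $E$-modules.

Deform $\phi_0$ through functions $\phi_t$, on a compact subset of the base of $O$, so that $\{\phi_t\ge0\}$ acquires one $1$-handle along the segment. Keep $\phi_t$ small enough that the front $z^2=\phi_t^3$ stays in $O$. The front $z^2=\phi_1^3$ describes the cusp connected sum of the two components. The sheaf $(A\otimes E)_O\oplus E_{U(\phi_1)}$ agrees with the previous one outside a compact subset of $O$, so we can glue it in. After doing this for all $j$ we have a connected embedded Legendrian $Q'$ which satisfies (P1) and (P2).

\emph{Step 4: the regular homotopy class.} Consider the following sequence of fronts. Start with $\Lambda'$. Create $g$ standard unknots, by letting $\epsilon$ pass through zero in the formula of Step 1. Move them by regular homotopies to the spheres of Step 2. Finally perform Step 3. This sequence is the front of a Legendrian immersion of a cobordism $M$ into $J^1(\Lambda\times[0,1])$. The cobordism has $g$ handles of index $0$, which are cancelled by $g$ handles of index $1$. So $M\cong\Lambda\times[0,1]$, and this identifies $Q'$ with $\Lambda$.

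The differential of the immersion gives an isomorphism of $TM\otimes\C$ with the pullback of $\xi\oplus\C$. At the two ends it restricts to the stabilizations of the isomorphisms $T\Lambda\otimes\C\cong\xi$ defined by $\Lambda'$ and by $Q'$. So these two isomorphisms, together with the maps they cover, are stably homotopic. They are then homotopic, because $U(n)\to U(n+1)$ is $2n$-connected and $n+1\le2n$. By the h-principle for Legendrian immersions \cite[Section 16.1]{EM2}, the Legendrian $Q'$ is regularly homotopic to $\Lambda'$, and so to the zero section.

\emph{Step 5: the formal class.} Let $d$ be a count of this regular homotopy. Choose a disk in $\Delta$ which was not used in Step 3. Over it, push the sheet $f_1$ through the sheet $f_2$ along a domain $N$ with $\varepsilon\chi(N)=-d$. Call the result $Q_m$. Over this disk the sheaf is still the direct sum \eqref{e:sum} tensored with $E$, so (P2) persists, as does (P1). The combined regular homotopy has count zero. By Lemma \ref{l:whitney}, the pattern $Q_m$ is formally isotopic to the zero section.
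\end{proof}

\section{Examples}\label{s:examples}

In this section we assemble the examples and prove the two theorems, which we restate. The sums of torus knots in the first proof are modeled on \cite[Theorem 4.1]{EH2}.

\begin{theoremA}
Let $P$ be a punctured Riemann surface. Then every class in $H_1(P\times\R)$ contains a Legendrian knot with $\nu=k$, for every positive integer $k$. Moreover $\nu$ is always finite, and it is unbounded on every free homotopy class.
\end{theoremA}
\begin{proof}
Finiteness follows from Proposition \ref{p:finite}.

Let $K\subset H$ be any Legendrian knot, and let $g(K)$ be its genus in $S^3$. Put $C=2g(K)-1-\tb(K)$. By Bennequin's inequality, every representative of the knot type has $\tb\le\tb(K)+C$, and those with $\tb=\tb(K)$ have $|\rot|\le C$.

Choose an integer $e>C$, and put $q=2e+1$ and $p=kq+e$. Let $T$ be the $(-p,q)$ torus knot. We take $e$ so large that $T$ is not a prime summand of $K$ in $S^3$. By Theorem \ref{t:EH}(c), the representatives $T_r$ of $T$ with maximal $\tb$ are indexed by their rotation numbers $r$ in the set
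\[
S=\{aq\pm e: a=k-1,k-3,\dots,1-k\}.
\]
This set is symmetric about zero, does not contain zero, and has $k$ positive elements. Distinct elements differ by at least $2e\ge2C+2$. For positive $r\in S$ put
\[
K^r=K\#T_r\#T_{-r}\subset H .
\]
These $k$ knots are freely homotopic to $K$. They have the same smooth type, $\tb$ and $\rot$, so they are formally isotopic to each other.

We claim that they are pairwise distinct, even in $S^3$. Write $K^r$ as the sum of a list of prime Legendrian knots in $S^3$. (If $K$ is an unknot there, it only contributes stabilizations \cite{EF}.) Exactly two entries have type $T$. The total amount by which the entries fall short of their maximal $\tb$ is at most $C$, and the moves in Theorem \ref{t:EH}(b) preserve this total. So in every equivalent list, the rotation number of an entry of type $T$ lies within $C$ of a unique element of $S$. Moving a stabilization changes the rotation number by one, so it does not change this element. The unordered pair $\{r,-r\}$ is therefore an invariant. This proves the claim. Hence $\nu$ is unbounded on the free homotopy class of $K$.

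Now let $K=K_h$ be the knot from Proposition \ref{p:one}, and let $K'$ be formally isotopic to the knots $K^r$. By Theorem \ref{t:EH}(a) and Lemma \ref{l:trick}, the knot $K'$ is Legendrian isotopic to a sum of two representatives of $T$ and a knot $K''$ which is smoothly isotopic to $K$ in $H$. Move all stabilizations to $K''$. Then
\[
K'=K''\#T_r\#T_{r'},\qquad r,r'\in S.
\]
Comparing classical invariants gives $\tb(K'')=\tb(K)$ and
\[
|r+r'|=|\rot(K)-\rot(K'')|\le2C.
\]
Since $r$ and $-r'$ both lie in $S$, this forces $r'=-r$ and $\rot(K'')=\rot(K)$. Thus $K''$ is formally isotopic to $K$. As $\nu(K)=1$, it is Legendrian isotopic to $K$. So $K'$ is one of the $k$ knots $K^r$, and $\nu(K^r)=k$.
\end{proof}

\begin{remark}\label{r:homotopy}
The proof gives every value $\nu=k$ in each free homotopy class which contains a knot with $\nu=1$. By the proof of Proposition \ref{p:one}, this includes all classes represented by non-separating simple closed curves on $\pa H$.
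\end{remark}

\begin{theoremB}
Let $Y$ be a contact manifold of dimension at least five, some finite cover of which is an open subset of the boundary of a Liouville domain. Then any neighborhood of a closed connected Legendrian $\Lambda\subset Y$ contains infinitely many Legendrians formally isotopic to $\Lambda$, no two of which are related by a contactomorphism of $Y$. In particular $\nu(\Lambda)=\infty$.
\end{theoremB}
\begin{proof}
Let $Z$ and $Q_m$ be the patterns from Lemma \ref{l:zero} and Proposition \ref{p:pattern}. For even $m$ put
\[
\Lambda_m=Q_m(Z(\Lambda)).
\]
These Legendrians can be placed in the given neighborhood, and they are formally isotopic to $\Lambda$.

Let $\pi\colon\tilde Y\to Y$ be any finite contact covering with $\tilde Y$ open in the boundary of a Liouville domain $X$. Let $\Lambda^*$ be a component of $\pi^{-1}(\Lambda_m)$. Then $\Lambda^*=\tilde Q_m(\tilde Z(\tilde\Lambda))$, where $\tilde\Lambda$ is a component of $\pi^{-1}(\Lambda)$, and $\tilde Q_m$ and $\tilde Z$ are the preimages of the patterns in $J^1\tilde\Lambda$. These preimages are connected, since the patterns are smoothly isotopic to the zero section. Properties (P1) and (P2) pull back, so $\tilde Q_m$ has type $m$. Lemmas \ref{l:zero} and \ref{l:glue}(a) give $R(X,\tilde Z(\tilde\Lambda))=0$. Lemmas \ref{l:glue}(b) and \ref{l:type} then give
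\begin{equation}\label{e:final}
\tau(R(X,\Lambda^*))=m .
\end{equation}

Suppose that a contactomorphism $\psi$ of $Y$ takes $\Lambda_m$ to $\Lambda_{m'}$. Then $\Lambda^*$ is also a component of the preimage of $\Lambda_{m'}$ under the covering $\psi\circ\pi$. Applying \eqref{e:final} to both coverings gives $m=m'$. Finally, a Legendrian isotopy extends to a contact isotopy, so the $\Lambda_m$ lie in distinct Legendrian isotopy classes.
\end{proof}

\end{document}
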